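\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.25in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}

\title{\bfseries KPZ Equation from Unknown Stationary Measures via a Coupling Proof of the Second-Order Boltzmann-Gibbs Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

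\begin{abstract}
We prove a second-order Boltzmann-Gibbs principle for conservative particle systems whose stationary measures are not known, with or without the asymmetry. It applies to attractive mass transport models with bounded occupation numbers and an unbiased transport kernel, perturbed by an arbitrary weak bias. The kernel need not be close to a reversible, factorising or solvable one. The proof replaces Dirichlet forms by an expansion in total variation of the local law of the process, which is iterated over scales. As an application, we show that the height function converges to the Cole-Hopf solution of the KPZ equation, at every density and from every continuous initial profile. The coefficients of the limit are given by the unknown stationary measures, which we prove to be twice differentiable in the density.
\end{abstract}

\tableofcontents

\section{Introduction}
The \emph{Boltzmann-Gibbs principle} of Brox and Rost \cite{br} replaces a local observable of a conservative system, inside a space-time average, by a linear function of the density. To see the nonlinearity of the Kardar-Parisi-Zhang (KPZ) equation one also needs the quadratic term. This is the \emph{second-order} principle of Gon\c calves and Jara \cite{gj}. Together with the uniqueness of energy solutions \cite{gp}, it has led to the stochastic Burgers equation for many weakly asymmetric models.

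Its hypotheses have been weakened several times. Markov measures are treated in \cite{gjse}, and the spectral gap is dispensed with in \cite{gjsi}. Gon\c calves, Ricciuti and Sch\"utz \cite{grs}, whose work is our starting point, allow correlated measures whose correlations vanish as a power of the system size, and apply their result to the Katz-Lebowitz-Spohn model. These proofs all begin with a stationary measure for which the effect of a particle jump can be computed. Most conservative dynamics come with no such formula, and the weak universality conjecture predicts the KPZ equation for them too.

The closest result for particle systems is due to Yang \cite{ya2}. He adds a general local drift of relative size $N^{-1}$ to the simple exclusion process with asymmetry $N^{-1/2}$. The stationary measure is then unknown, but the dynamics is a vanishing perturbation of symmetric exclusion, and both the proof and the limiting coefficients rest on Bernoulli measures. For real-valued interfaces, the theorems of Hairer and Quastel \cite{hq} and of Adhikari and Chatterjee \cite{ac} are likewise expansions around an explicit model, a linear equation with additive noise.

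Here we derive the KPZ equation when there is no explicit measure to expand around. We consider the parallel mass transport models of Evans, Majumdar and Zia \cite{emz}, in which every site sends a random part of its particles to a neighbour. Their stationary measures factorise only for special kernels. We take any attractive kernel of full support which moves half of the particles on average, and add a bias of the critical size $N^{-1/2}$ with arbitrary dependence on the occupation number. Theorem~\ref{thm:bg} is the second-order principle for these models, and Theorem~\ref{thm:kpz} is their convergence to the KPZ equation. We know of no earlier derivation of this equation from a lattice gas whose unperturbed dynamics has unknown stationary measures.

The proof controls conditional expectations directly. Let $W$ be a bounded function of a box of size $r$, with no smoothness, and run the dynamics for a time of order $(Lr)^2$. Inside the box, the main remaining effect of the initial condition is a shift of the density by about $L^{-1/2}$ standard deviations. We reproduce this effect in a second copy of the process, started from a flat profile, by tilting its jumps. A feedback control then makes the two copies agree exactly in the box, at a small cost in entropy. Expanding the density of the tilt, we find that the expectation of $W$ is a quadratic polynomial in the smoothed initial density, up to an error $L^{-3/2}$. The error is again a bounded function of a box, so the argument can be repeated. The influence of the bias on each scale is controlled by the estimate from the preceding scales.

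Several ingredients are borrowed. Control of one copy towards another is the idea of asymptotic or generalised couplings \cite{hms,bks}. Multi-scale proofs of the second-order principle appear in \cite{gj,gjsi,grs}, and separating finitely many relevant terms from a contracting remainder is the usual scheme of the renormalisation group, as in \cite{bk}. In the last step we use the microscopic Cole-Hopf transformation \cite{ga,bg}, in the approximate form developed in \cite{dt,ya1,ya2}. The new part is the expansion in total variation and its iteration.

Our argument uses attractiveness and the linearity of the unperturbed mean current. In particular, it does not cover the Katz-Lebowitz-Spohn model. We do not treat non-gradient dynamics, the infinite line, or the stationary state of the biased process.

\section{Statement of Results}
\subsection{The Second-Order Boltzmann-Gibbs Principle}
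Fix an integer $K\ge1$, let $\T_N=\Z/N\Z$ and set $\eps=N^{-1/2}$. For $0\le n\le 2K$, let $q^N_n$ be a probability measure on
\[
I_n:=\{k\in\Z:\ 0\le k\le K,\ 0\le n-k\le K\}.
\]
We study the following Markov chain on $\{0,\dots,2K\}^{\T_N}$. At time $t$, each site $x$ independently draws $k_t(x)$ from $q^N_{\eta_t(x)}$ and sends that many particles to the left:
\[
\eta_{t+1}(x)=\eta_t(x)-k_t(x)+k_t(x+1).
\]
Equivalently, boxes of capacity $K$ are grouped in neighbouring pairs, the pairing alternates in time, and each pair pools its $n$ particles and puts $k$ of them in its left box.

\subsubsection{Assumptions}
\begin{enumerate}
\item[] \textbf{\textsc{Assumption 1} (Unperturbed Kernel).} For each $n$ we are given a probability measure $q_n$ on $I_n$ with full support and mean $n/2$. We call its variance $\Gamma(n)$.

\item[] \textbf{\textsc{Assumption 2} (Weak Asymmetry).} The signed measures $\eps^{-1}(q^N_n-q_n)$ converge as $N\to\infty$. We write the mean of $q^N_n$ as $n/2+\eps F_N(n)$, and set $F:=\lim_N F_N$.

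\item[] \textbf{\textsc{Assumption 3} (Attractiveness).} For $\mu=q$ and $\mu=q^N$, all $n<2K$ and all $k$,
\[
\mu_{n+1}([0,k])\le\mu_n([0,k])\le\mu_{n+1}([0,k+1]).
\]
\end{enumerate}
The condition on the mean holds whenever the two boxes of a pair are treated symmetrically. If the inequalities in Assumption 3 are strict for $q$, apart from those which read $0\le0$ or $1\le1$, then they hold for every perturbation $q^N$ once $N$ is large.

\begin{remark}\label{rem:example}
By \cite{emz}, the stationary measure factorises exactly when $q_n(k)$ is proportional, for each $n$, to a product $f(k)g(n-k)$. For $K=3$ this forces
\[
q_2(0)\,q_3(2)\,q_4(1)=q_2(1)\,q_3(0)\,q_4(2).
\]
Take $q_3=(a,\frac12-a,\frac12-a,a)$ and all other $q_n$ uniform. Assumptions 1 and 3 hold, the latter strictly, for every $a\in(0,\frac13)$. The identity holds only for $a=\frac14$.
\end{remark}

\subsubsection{Main Result}
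The stationary measures enter only in the identification of constants. The following facts are proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:nu}
For each $\rho\in(0,2K)$, the chain on $\Z$ with kernel $q$ has a unique translation invariant stationary measure $\nu_\rho$ under which the spatial density is almost surely $\rho$. Under $\nu_\rho$ the variance of $\eta(0)$ is $4E_{\nu_\rho}[\Gamma(\eta(0))]$. There is $c>0$ such that, for all $\rho$, all $A>0$ and all intervals $I$,
\begin{equation}\label{eq:subgauss}
\nu_\rho\Big(\Big|\sum_{x\in I}(\eta(x)-\rho)\Big|>1+A|I|^{1/2}\Big)\le2e^{-cA^2}.
\end{equation}
\end{proposition}

For a function $W$ of finitely many sites, set $\bar W(\rho):=E_{\nu_\rho}[W]$. Functions of $n$ are regarded as functions of $\eta(0)$. Fix a compact interval $J\subset(0,2K)$ and a density $\rho\in J\cap N^{-1}\Z$. The quadratic term will be carried by
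\[
Q(n):=(n-\rho)^2-4\Gamma(n),\qquad\text{for which}\quad \bar Q(\rho+\lambda)=\lambda^2 .
\]
Set $R_*:=N^{0.68}$ and $\Lambda:=N^{1/1000}$. We call a configuration \emph{$A$-regular} if
\[
\Big|\sum_{x\in I}(\eta(x)-\rho)\Big|\le A|I|^{1/2}\qquad\text{for all intervals $I$ with $|I|\le R_*$.}
\]

\begin{theorem}[Second-Order Boltzmann-Gibbs Principle]\label{thm:bg}
Let Assumptions 1, 2 and 3 hold, and let $W$ depend on finitely many sites.
\begin{enumerate}[i)]
\item The function $\bar W$ is of class $C^2$ on $(0,2K)$.
\item There are constants $b_i=b_i(W,N,\rho)$, $i=0,1,2$, such that, for every $C>0$ and all large $N$,
\[
\Big|\E_\eta\big[W(\eta_t)-b_0-b_1(\eta_t(0)-\rho)-b_2Q(\eta_t(0))\big]\Big|\le\Lambda(1+t)^{-3/4}
\]
for all $(\log N)^C$-regular $\eta$ and all $t\le R_*^2$. Moreover, $b_i-\bar W^{(i)}(\rho)/i!\to0$. These statements are uniform in $\rho\in J\cap N^{-1}\Z$.
\end{enumerate}
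\end{theorem}

The expectation refers to the biased dynamics. At $t=R_*^2$ the bound is $o(1/N)$, which is the precision needed for the KPZ limit. We have not optimised the numerical exponents in $R_*$ and $\Lambda$.

\subsection{Application to the Height Fluctuations}
A \emph{height function} of $\eta$ is a map $h:\Z\to\Z$ with $h(x+1)-h(x)=\eta(x)$. It evolves by $h_{t+1}(x)=h_t(x)+k_t(x)$.

\subsubsection{Cole-Hopf Solutions of the KPZ Equation}
Let $\dot{\mathscr W}$ be a space-time white noise on the torus $\T$. For $\rho\in(0,2K)$ consider
\begin{equation}\label{eq:kpz}
\partial_t\mathscr H=\tfrac18\Delta\mathscr H+\tfrac12\bar F''(\rho)(\nabla\mathscr H)^2+\bar\Gamma(\rho)^{1/2}\,\dot{\mathscr W}.
\end{equation}
Put $\vartheta=4\bar F''(\rho)$. The \emph{Cole-Hopf solution} is defined by requiring that $\mathscr Y=(e^{\vartheta\mathscr H}-1)/\vartheta$, read as $\mathscr H$ if $\vartheta=0$, solves the It\^o equation
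\begin{equation}\label{eq:she}
\partial_t\mathscr Y=\tfrac18\Delta\mathscr Y+\bar\Gamma(\rho)^{1/2}(1+\vartheta\mathscr Y)\,\dot{\mathscr W}.
\end{equation}
For continuous initial data, \eqref{eq:she} has a pathwise unique continuous solution \cite{wa}. If $1+\vartheta\mathscr Y$ is positive initially, it stays positive \cite{mu}. By linearity and positivity, the uniform distance between two solutions of \eqref{eq:kpz} with the same noise does not increase.

\subsubsection{Convergence of the Fluctuations}
\begin{theorem}\label{thm:kpz}
Let Assumptions 1, 2 and 3 hold. Suppose that the system has a deterministic number $\rho_NN$ of particles, with $\rho_N\to\rho\in(0,2K)$. There are constants
\[
c_N=\tfrac12\rho_N+\eps\bar F(\rho)+o(\eps),\qquad v_N=\tfrac12+\eps\bar F'(\rho)+o(\eps),
\]
which depend on the initial condition only through $\rho_N$, with the following property. Let $\mathsf h_t(x)=h_t(x)-\rho_Nx-c_Nt$, interpolated linearly in $x$, and let
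\[
\mathscr H^N_t(u):=N^{-1/2}\,\mathsf h_{tN^2}(Nu-v_NtN^2),\qquad u\in\T,
\]
interpolated linearly in $t$. If $\mathscr H^N_0$ converges in distribution in $C(\T)$ to $\mathscr H_0$, then $\mathscr H^N$ converges in distribution in $C([0,T_0]\times\T)$, for every $T_0$, to the Cole-Hopf solution of \eqref{eq:kpz} started from $\mathscr H_0$, with noise independent of $\mathscr H_0$.
\end{theorem}

Taking a spatial derivative, the density fluctuation field converges to the solution $\nabla\mathscr H$ of the stochastic Burgers equation.

\begin{remark}
A constant field corresponds to $q_n^N(k)\propto q_n(k)e^{\eps k}$, and then $F=\Gamma$. We have $\bar\Gamma>0$ on $(0,2K)$: otherwise, by Proposition~\ref{prop:nu}, $\eta(0)$ would be equal to $\rho$ and also belong to $\{0,2K\}$. Since $\bar\Gamma$ tends to zero at both endpoints, the nonlinearity in \eqref{eq:kpz} is non-zero on a non-empty open set of densities.
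\end{remark}

\section{Proof of the Second-Order Boltzmann-Gibbs Principle}
Throughout, $\ell:=\lceil\log^2N\rceil$ and $L:=\lfloor N^{10^{-6}}\rfloor$, so that $L^{1000}\le\Lambda$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We take union bounds over polynomially many events without comment. We write $X\lesssim Y$ or $X=\tO(Y)$ if $|X|\le(\log N)^CY$ for some constant $C$.

A configuration is \emph{regular} if it is $A$-regular with $A\lesssim1$. A statement about regular configurations is meant to hold, for each $C$, uniformly over the $(\log N)^C$-regular ones, and the powers of $\log N$ in its conclusion may depend on $C$. We say that \emph{regularity propagates up to time $T$} if, from regular initial data, $\eta_t$ is regular for all $t\le T$ w.o.p. The \emph{flat} configuration has height $\lfloor\rho x\rfloor$. All estimates are uniform in $\rho$.

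For $v\in[\frac14,\frac34]$, let $p_t$ be the Binomial$(t,v)$ distribution and $p_t\star f(x):=\sum_yp_t(y)f(x+y)$. With $\nabla f(x)=f(x+1)-f(x)$, we use the Gaussian tails of $p_t$ and the standard bounds
\begin{equation}\label{eq:heat}
\|p_t\|_\infty\le\frac{C}{(1+t)^{1/2}},\qquad
\|\nabla^jp_t\|_1\le\frac{C}{(1+t)^{j/2}},\qquad
\sum_t\|p_t-p_t(\cdot+d)\|_2^2\le C|d|,
\end{equation}
for $j=1,2$. They also hold for the periodised kernel on times of order at most $N^2$.

\subsection{The Basic Coupling}
Let $U_t(x)$ be independent uniform variables and let $\cF_t$ be generated by those with time index less than $t$. We construct all copies of the process by $k_t(x)=\kappa_{\eta_t(x)}(U_t(x))$, where $\kappa_n$ is the quantile function of $q^N_n$. Assumption 3 says that $\kappa_{n+1}-\kappa_n\in\{0,1\}$. A site is \emph{active} if its occupation number is neither $0$ nor $2K$, that is, if its jump is random.

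\begin{lemma}\label{lem:basic}
The following holds.
\begin{enumerate}[i)]
\item The evolution preserves the order of height functions, and $\sup_x|h_t(x)-h'_t(x)|$ does not increase.
\item Two configurations which differ by one particle do so at all times. The position $X_t$ of this \emph{second-class particle} satisfies w.o.p.
\[
|X_t-X_0+t/2|\le\delta_t:=\tfrac12\sqrt t\log N+C\eps t .
\]
If $h_0=h_0'$ on $[a,b]$, then w.o.p.\ $h_t=h_t'$ on $[a+\delta_t,b-\delta_t]-t/2$.
\item Suppose that $h_0'-h_0$ is periodic, vanishes somewhere, and has $\ell^1(\T_N)$ norm $m$. For $t\le N/2$, the expected number of sites at which $\eta_t\ne\eta_t'$ is at most $Cm(1+t)^{-1/2}$. For the chain on $\Z$ with kernel $q$ and $\|h_0'-h_0\|_{\ell^1(\Z)}=m$, this holds for all $t$.
\item If $\eta_0$ is regular, there is $\ell_0\lesssim1$ such that w.o.p.\ every interval of length $\ell_0$ contains an active site of $\eta_1$.
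\item Let $L\le r\le R_*$ and $B_j=[-j\ell r,j\ell r]$. Let $h,h'$ be regular with $0\le h'-h\le H\lesssim r^{1/2}$ on $B_3$. There is a regular $h''$ with $h\le h''\le h+H$, which equals $h'$ on $B_2$ and $h$ outside $B_3+N\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The map $(a,b)\mapsto a+\kappa_{b-a}$ is non-decreasing in both variables and commutes with the addition of integers.

ii) If the smaller configuration has $n$ particles at $X_t$, the extra particle moves left when $\kappa_{n+1}-\kappa_n=1$, and stays otherwise. The probability of moving is
\begin{equation}\label{eq:tagrate}
\tfrac12+\eps\big(F_N(n+1)-F_N(n)\big).
\end{equation}
Azuma's inequality gives the first claim. For the second, pass from one configuration to the other by adding or removing one particle at a time outside $[a,b)$.

iii) One can pass from $h_0\wedge h_0'$ to either function by raising one height at a time. Indeed, among the sites of a period which are still too low, one that minimises $h(x)-Kx$ can be raised. So we may assume $m=1$. Then $h'_t-h_t$ is the indicator of an interval, and the configurations differ at two sites as long as it is non-empty. Its length changes by the sum of two independent Bernoulli variables of mean $\frac12+O(\eps)$, minus one. It is dominated by a lazy random walk with drift $C\eps$, which avoids zero up to time $t$ with probability at most $C((1+t)^{-1/2}+\eps)$.

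iv) Suppose that $(\eta_0(x),\eta_0(x+1))$ is neither $(0,0)$ nor $(2K,2K)$. The possible values of $\eta_1(x)$ form an integer interval with midpoint in $(0,2K)$, so $x$ becomes active with probability at least $c>0$. In an $A$-regular configuration with $A\ge1$, every interval of length $CA^2$ contains such a pair. Disjoint pairs are independent, so we can take $\ell_0$ of order $A^2\ell$.

v) Let $\Theta=h'$ on $B_2$. Continue it by the integer part of a line of slope $\rho+Ar^{-1/2}$ on the left and $\rho-Ar^{-1/2}$ on the right. For a large enough $A\lesssim1$ we have $\Theta\le h$ at the endpoints of $B_3$. Set $h''=h\vee(h'\wedge\Theta)$ on $B_3$. Maxima and minima preserve two-sided bounds on increments.
\end{proof}

The next lemma turns bounds on conditional expectations into bounds on space-time sums. It takes the place of the Kipnis-Varadhan inequality.

\begin{lemma}[Averaging]\label{lem:avg}
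Let $G_t(x)$, $t\le N^3$, $x\in\T_N$, be $\cF_t$-measurable and bounded by a power of $N$. Let $\tau\ge1$, let $\beta\ge N^{-3}$ be non-increasing, and suppose that w.o.p.
\[
|\E[G_t(x)\,|\,\cF_{t-s}]|\le\beta(s)\qquad\text{for all }0\le s\le t\wedge\tau.
\]
Then, for every deterministic array $\chi$, w.o.p.
\begin{equation}\label{eq:avg}
\sum_{t,x}\chi_t(x)G_t(x)\lesssim\sum_t\|\chi_t\|_1\beta(t\wedge\tau)+\max_{s\le\tau}(1+s)^{1/2}\beta(s)\Big(\sum_t\|\chi_t\|_1^2\Big)^{1/2}.
\end{equation}
If $G_t(x)$ is determined by $h_t(x)$, $h_t(x+1)$ and $\cF_{(t-\tau)^+}$, the last term can be replaced by $\max_{s\le\tau}(1+s)\beta(s)\,\|\chi\|_2$, the norm being taken over space and time.
\end{lemma}

\begin{proof}
Telescope $G_t(x)$ along its conditional expectations at lags $0,1,2,4,\dots,\tau$, with $\cF_t=\cF_0$ for $t<0$. The last conditional expectation gives the first term of \eqref{eq:avg}. The difference between consecutive lags $s<s'$ is at most $2\beta(s)$ w.o.p. When $t$ runs through a residue class modulo $s'$, the spatial sums of these differences are martingale increments. Truncating and recentring them makes a negligible change. Azuma's inequality in each class, and the Cauchy-Schwarz inequality over the classes, give the second term.

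Under the additional hypothesis, differences at distance greater than $s'+1$ are independent given $\cF_{t-s'}$, because they involve disjoint sets of uniform variables. Divide the sites into $O(s')$ classes with this spacing. In each of the $O(s'^2)$ space-time classes, the individual terms are martingale increments in lexicographic order, and we conclude in the same way.
\end{proof}

\subsection{Total Variation Estimate}
We now show that processes with nearby heights have nearby local laws.

\begin{lemma}\label{lem:tv}
Let $L\le r\le R_*$ and $\tau=\lfloor r^2\wedge(r/\eps)\rfloor$, and suppose that regularity propagates up to time $\tau$. Let $H$ be an integer with $1\vee\eps r\le H\le r^{1/2}$. If $h,h'$ are regular and the oscillation of $h'-h$ on $B_3$ is at most $H$, then the laws of $\eta_\tau$ and $\eta'_\tau$ on $B_1-\lfloor\tau/2\rfloor$ are at total variation distance $\tO(H\sqrt{r/\tau})$.
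\end{lemma}

\begin{proof}
Add a constant to $h'$ so that $0\le h'-h\le H$ on $B_3$. Since $\delta_\tau=o(\ell r)$, Lemma~\ref{lem:basic} ii) allows us to replace $h'$ by the function $h''$ of item v). Let $h^j_t$, $0\le j\le H$, be the coupled processes started from the regular functions $h''\wedge(h+j)$. Then $h^j_t-h^{j-1}_t\in\{0,1\}$. By item ii), w.o.p.\ this difference is supported on $\tO(r)$ sites for $t\le\tau$. By item iv), w.o.p.\ all these processes have an active site in every interval of length $\ell_0\lesssim1$, for $1\le t\le\tau$.

We construct a controlled copy $\hat h$, started from $h''$. Let $w=\lfloor(\tau/(2H\ell))^{1/2}\rfloor$. This is at least a positive power of $N$, and $\eps w\to0$. After one free step there are $H$ stages of duration $\ell w^2$, numbered $j=H,\dots,1$. Stage $j$ starts with $\hat h=h^j$, and succeeds if it ends with $\hat h=h^{j-1}$. The control is switched off after the last stage, or after a failure.

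During stage $j$, put $g=\hat h-h^{j-1}$. Call $x$ a \emph{boundary site} if $g(x)\ne g(x+1)$, and a \emph{controlled site} if $g(x)=g(x+1)=1$ and $x$ is active. At each controlled site, independently with probability $\pi$, lower the jump of $\hat h$ by one if the result stays in $I_n$. All other jumps are those of the basic coupling. Then $g$ stays $\{0,1\}$-valued.

Write $m=\sum_xg(x)$, and let $n_b$ and $n_c$ count the boundary and controlled sites. Given the past, the next value of $g$ has independent coordinates and mean $\bar g+d$, where $\bar g(x)=\frac12(g(x)+g(x+1))$. At a boundary site, $|d|\le C\eps$ and the variance is at least $\frac15$. At a controlled site, $d\le-c\pi$. Elsewhere $d=0$. Let $G$ be the uniform distribution on $w$ consecutive sites, and define
\[
\Psi(g):=\sum_xg(x)-\tfrac14\|G*g\|_2^2\in[\tfrac34m,m].
\]
We have $\|G\|_2^2=1/w$ and, since $0\le\bar g\le1$,
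\[
\|G*(\bar g+d)\|_2^2\ge\|G*g\|_2^2-\tfrac14\|\nabla G*g\|_2^2-2\|d\|_1\ge\|G*g\|_2^2-\frac m{w^2}-2\|d\|_1 .
\]
The expected increment of $\Psi$ is therefore at most
\[
\sum_xd(x)+\tfrac12\|d\|_1+\frac m{4w^2}-\frac{n_b}{20w}
\le-c\pi n_c-\frac{n_b}{40w}+\frac m{4w^2}.
\]
Looking at each run of ones of $g$, we see that $m\le\ell_0(n_b+n_c)$ w.o.p. Choose $\pi=C\ell_0/w^2$ with $C$ large, and note that $\pi=o(1/w)$. The expected increment is then at most $-\Psi/w^2$ w.o.p. Hence each stage succeeds w.o.p., and the expected sum of $m$ over the stage is $\tO(w^2r)$.

By the full support assumption, the law of a controlled jump has relative entropy at most $C\pi^2$ with respect to $q_n^N$. By the chain rule and convexity, the path law of $\hat h$ has relative entropy
\[
\tO(H\pi^2w^2r)=\tO(H^2r/\tau)
\]
with respect to the law of the process started from $h''$. As $\hat h_\tau=h^0_\tau$ w.o.p., Pinsker's inequality gives the result.
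\end{proof}

\subsection{A Priori Estimates}
The bias is controlled by induction over $S=N^{j/100}$, $j=0,\dots,67$. The hypothesis is the following.
\begin{enumerate}
\item[] $\mathsf H(S)$: Regularity propagates up to time $S^2$. There are constants $a_0,a_1$ such that $\tilde F(n):=F_N(n)-a_0-a_1(n-\rho)$ satisfies
\[
|\E_\eta[\tilde F(\eta_t(x))]|\le\Lambda(1+t)^{-1/2}\qquad\text{for regular $\eta$, all $x$ and $t\le S^2$.}
\]
\end{enumerate}
Clearly $\mathsf H(1)$ holds, and there we take $a_0=a_1=0$. From now on we assume $\mathsf H(S)$ and put $S'=SN^{1/100}\le R_*$. The case $t=0$ shows that $a_0,a_1=O(\Lambda)$. Define
\[
v=\tfrac12+\eps a_1,\qquad c_*=\tfrac12\rho+\eps a_0,\qquad x_t=\lfloor vt\rfloor,\qquad\zeta_t(x)=h_t(x)-\rho x-c_*t,
\]
and $\xi_t(x)=k_t(x)-\E[k_t(x)\,|\,\cF_t]$. Then $\zeta_{t+1}=p_1\star\zeta_t+\xi_t+\eps\tilde F(\eta_t)$, so that
\begin{equation}\label{eq:duhamel}
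\zeta_T=p_T\star\zeta_0+\sum_{t<T}p_{T-1-t}\star\xi_t+D_T,\qquad D_T:=\eps\sum_{t<T}p_{T-1-t}\star\tilde F(\eta_t).
\end{equation}

\begin{lemma}\label{lem:apriori}
We have $|a_1|\le C$. From regular initial data, w.o.p.\ for all $T\le S'^2$ and all $x,y$:
\begin{enumerate}[i)]
\item $|D_T(x)|\le N^{-0.48}\sqrt T$ and $|D_T(x)-D_T(y)|\le N^{-0.48}|x-y|$;
\item $\eta_T$ is regular and $\zeta_T(x-x_T)-\zeta_0(x)\lesssim T^{1/4}$;
\item a second-class particle satisfies $|X_T-X_0+vT|\le\sqrt T\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta_0$ be $A$-regular, let $\sigma$ be the first time at which $(A+\ell)$-regularity fails, and let $\tau=\lfloor S^2\rfloor$. By $\mathsf H(S)$ and the Markov property, Lemma~\ref{lem:avg} applies to $\tilde F(\eta_t(x))\one_{\{\sigma>t-\tau\}}$ with $\beta(s)=\Lambda(1+s)^{-1/2}$. With \eqref{eq:heat} it gives, for $T\le\sigma\wedge S'^2$,
\[
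D_T(x)\lesssim\eps\Lambda\sqrt T\,(1+\sqrt T/S),\qquad
D_T(x)-D_T(y)\lesssim\eps\Lambda|x-y|(1+\sqrt T/S).
\]
This is i) up to time $\sigma$. By Azuma's inequality, the martingale term of \eqref{eq:duhamel} is w.o.p.\ at most $T^{1/4}\log N$, and its increments are at most $|x-y|^{1/2}\log N$. So $\eta_T$ is $(A+\log N+1)$-regular for $T\le\sigma\wedge S'^2$. Hence $\sigma>S'^2$ w.o.p., and i) and ii) follow.

For $S=1$, item iii) follows from Lemma~\ref{lem:basic} ii). Otherwise let $r=\lfloor S\wedge N^{0.45}\rfloor$, let $\eta'$ be $\eta$ with one more particle, and put
\[
G_t=\sum_x\big[\tilde F(\eta'_t(x))-\tilde F(\eta_t(x))\big].
\]
By \eqref{eq:tagrate}, $G_t=O(1)-a_1$, and the second-class particle jumps with probability $v+\eps G_t$. The function $W_x(\eta)=\E_\eta[\tilde F(\eta_{r^2}(x-\lfloor r^2/2\rfloor))]$ is at most $\Lambda/r$ in absolute value on regular configurations. By Lemma~\ref{lem:basic} ii), up to a negligible error it depends only on the sites within distance $\ell r$ of $x$. In
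\[
\E[G_{2r^2}]=\sum_x\E\big[W_x(\eta'_{r^2})-W_x(\eta_{r^2})\big],
\]
all but $\tO(r)$ terms are therefore negligible. Lemma~\ref{lem:tv} with $H=1$ bounds each of the others by $\tO(\Lambda r^{-3/2})$. Thus $\E[G_{2r^2}]\lesssim\Lambda r^{-1/2}$. As this tends to zero, $|a_1|\le C$.

By ii), the same bound holds w.o.p.\ for $\E[G_{t+2r^2}\,|\,\cF_t]$. Lemma~\ref{lem:avg} with $\tau=2r^2$ gives
\[
\eps\sum_{t<T}G_t\lesssim\eps r\sqrt T+\eps\Lambda r^{-1/2}T\le N^{-0.04}\sqrt T .
\]
Azuma's inequality for the martingale part of $X_T$ completes the proof of iii).
\end{proof}

\subsection{Enlarging the Box}
The Cole-Hopf transformation requires an exponential weight, which we include from the start. Fix $C_0>0$ and let $|\theta|\le C_0\eps$. All estimates below are uniform in $\theta$. Define
\[
\cP_{t,x}W(\eta):=\E_\eta\Big[\big(2\wedge e^{\theta(\zeta_t(-x)-\zeta_0(0))}\big)\,W(\eta_t(\cdot-x))\Big],\qquad\cP_t:=\cP_{t,x_t}.
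\]
Let $r\ge L^{100}$ be an integer with $R:=Lr\le S'$, and put
\[
T=R^2-r^2,\qquad x_*=x_{R^2}-x_{r^2},\qquad\cR:=\cP_{T,x_*}.
\]
By Lemma~\ref{lem:apriori} ii), from regular data the weights in $\cR$ and in $\cP_t$, $t\le S'^2$, are $1+\tO(N^{-0.16})$ w.o.p. In particular $\cP_{R^2}W=\cR\cP_{r^2}W$ on regular configurations, up to a negligible error.

An \emph{$r$-observable} is a function, bounded by a power of $N$, whose values at two regular configurations which agree on $[-\ell r,\ell r]$ differ by a negligible amount. \emph{Estimates on observables always refer to their values at regular configurations.} The main example is the normalised density
\[
u_r(\eta):=r^{1/2}\,p_{r^2}\star(\eta-\rho)(-x_{r^2})\lesssim1 .
\]
The operator $\cR$ maps $r$-observables to $R$-observables. Indeed, two regular configurations are joined through regular ones by changing one particle at a time from left to right, and Lemma~\ref{lem:apriori} iii) applies to each change. Likewise, $\cP_{r^2}W$ is an $r$-observable if $W$ depends on finitely many sites.

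\begin{proposition}\label{prop:step}
Let $z=L^{-1/2}u_R$. There are linear functionals $c_0,c_1,c_2$ and constants $m_1,m_2\lesssim1$, all independent of $\theta$, such that:
\begin{enumerate}[i)]
\item for every $r$-observable $W\lesssim1$, we have $c_i(W)\lesssim1$ and
\[
\cR W=c_0(W)+c_1(W)z+c_2(W)z^2+\tO(L^{-3/2});
\]
\item up to errors $\tO(L^{-10})$,
\[
\cR1=1,\qquad\cR u_r=z+m_1,\qquad\cR u_r^2=z^2+2m_1z+m_2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Removing the weight costs $\tO(N^{-0.16})$, so we take $\theta=0$. Fix a regular $\eta_0$. Let $\tau$ be as in Lemma~\ref{lem:tv} and let $T_1=T-\tau$. Write $y=x+vt$ and $g_t=p_t\star\zeta_0$.

\emph{Step 1: a forcing which reproduces the initial data.} Consider the region $T_1-r^2\le t\le T_1$, $|y|\lesssim r$. There $\nabla^2g_t\lesssim R^{-3/2}$, by regularity and \eqref{eq:heat}. Since $R^{-1/2}u_R=p_{R^2-t}\star\nabla g_t(-x_{R^2})$ and $R^2-t\le3r^2$, we can write
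\[
g_t(x)=a+z\,r^{-1/2}y+f_t(x),\qquad\nabla f\lesssim rR^{-3/2},\qquad f\lesssim r^2R^{-3/2}.
\]
Here $a$ is chosen so that $f$ vanishes at a point of the region at time $T_1-r^2$. The bound on $f$ extends to later times because $f_{t+1}=p_1\star f_t$.

Let $\psi$ be smooth, supported in $(-5,5)\times(-1,1)$, and equal to $1$ on $[-4,4]\times\{0\}$. Define, periodically in $x$,
\[
\Phi_t(x)=\psi\Big(\frac y{\ell r},\frac{T_1-t}{r^2}\Big)(g_t(x)-a),\qquad
\varphi_t=(\Phi_{t+1}-p_1\star\Phi_t)\one_{\{t<T_1\}} .
\]
Then $\sum_{t<T_1}p_{T_1-1-t}\star\varphi_t=\Phi_{T_1}$. If $g-a$ is replaced by any solution $\tilde f$ of $\tilde f_{t+1}=p_1\star\tilde f_t$, a Taylor expansion of $\psi$ bounds the resulting forcing by $C(r^{-1}|\nabla\tilde f|+r^{-2}|\tilde f|)$. The first-order terms in $\tilde f$ cancel because the cutoff moves with the mean of $p_1$. Apply this to $r^{-1/2}y$ and to $f$. As the support has $\tO(r^3)$ points, we obtain
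\begin{equation}\label{eq:forcing}
\varphi=z\varphi^1+\varphi^2,\qquad\|\varphi^1\|_2\lesssim1,\qquad\|\varphi^2\|_2\lesssim L^{-3/2},\qquad\|\varphi\|_\infty\lesssim r^{-3/2},
\end{equation}
where $\varphi^1$ does not depend on $\eta_0$.

\emph{Step 2: the tilted flat process.} Let $\hat\eta$ start from the flat configuration, with law $\mathbb P_\flat$. Fix $\ell_0\lesssim1$ such that w.o.p.\ it has an active site in every interval of length $\ell_0$, at times $1\le t\le T$. Move each value $\varphi_t(x)$ to the first active site of $\hat\eta_t$ in $[x,x+\ell_0)$, and discard it if there is none. The result $\hat\varphi_t$ is $\cF_t$-measurable and linear in $\varphi$, and $\|\hat\varphi_t\|_2^2\le\ell_0\|\varphi_t\|_2^2$. With $\Gamma_N(n)$ the variance of $q_n^N$, put
\[
\mathcal D(\varphi)=\prod_{t<T_1}\ \prod_{x\text{ active}}\Big(1+\frac{\hat\varphi_t(x)\hat\xi_t(x)}{\Gamma_N(\hat\eta_t(x))}\Big).
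\]
This is a probability density, under which the mean of each jump is shifted by $\hat\varphi_t(x)$. For every array $\varphi$, even complex, successive conditioning gives
\begin{equation}\label{eq:L2}
\E_\flat|\mathcal D(\varphi)|^2\le\exp(C\ell_0\|\varphi\|_2^2).
\end{equation}
Hence events of overwhelming probability under $\mathbb P_\flat$ remain so under our tilt. Moreover, the polynomial
\[
\Xi(\varphi):=\E_\flat\big[W(\hat\eta_T(\cdot-x_*))\,\mathcal D(\varphi)\big]
\]
is $\tO(1)$ on the complex ball $\|\varphi\|_2\le\ell_0^{-1/2}$. Let $c_i(W)$ be the Taylor coefficients at zero of $s\mapsto\Xi(s\varphi^1)$. Cauchy's estimates, \eqref{eq:forcing} and $z\lesssim L^{-1/2}$ give $c_i(W)\lesssim1$ and
\begin{equation}\label{eq:taylor}
\Xi(\varphi)=c_0(W)+c_1(W)z+c_2(W)z^2+\tO(L^{-3/2}).
\end{equation}

\emph{Step 3: counting discrepancies.} Run $\eta$ and the tilted process $\hat\eta$ with the same uniform variables, each with its own quantile functions. Let $\tau_0=\lfloor R^{4/3}\rfloor$, so that $\tau_0\le r^2\wedge N^{0.91}$. We claim that w.o.p., for $\tau_0\le t\le T$ and every interval $I$ of length at most $\sqrt{\tau_0}$,
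\begin{equation}\label{eq:disc}
\E\big[\#\{x\in I:\eta_t(x)\ne\hat\eta_t(x)\}\,\big|\,\cF_{t-\tau_0}\big]\lesssim\tau_0^{1/4}.
\end{equation}
Both configurations are regular at time $t-\tau_0$ w.o.p. Suppose first that the tilt is switched off at that time. The height difference has oscillation $\tO(\tau_0^{1/4})$ on intervals of length $\tO(\tau_0^{1/2})$. By Lemma~\ref{lem:basic} ii) and v), we may assume that its $\ell^1$ norm is $\tO(\tau_0^{3/4})$. Item iii) then gives \eqref{eq:disc}.

Now restore the tilt one time step after another. At time $j$ it changes the heights by $C\|\hat\varphi_j\|_1\lesssim r^{-1/2}$ in expected $\ell^1$ norm. By item iii), the total contribution of these changes is $\tO(r^{-1/2}\tau_0^{1/2})=\tO(\tau_0^{1/4})$. This proves the claim.

\emph{Step 4: comparing the heights.} By \eqref{eq:duhamel} and $|\hat\zeta_0|\le1$,
\[
\zeta_{T_1}-\hat\zeta_{T_1}=g_{T_1}-\sum_{t<T_1}p_{T_1-1-t}\star\hat\varphi_t+M+D_{T_1}-\hat D_{T_1}+O(1),
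\]
where $M=\sum_{t<T_1}p_{T_1-1-t}\star(\xi_t-\hat\xi_t+\hat\varphi_t)$. W.o.p.\ the terms $D$ and $\hat D$ are at most $N^{-0.48}R\le R^{1/3}$. By \eqref{eq:heat}, replacing $\hat\varphi$ by $\varphi$ in the second term costs $\tO(r\|\varphi\|_\infty)\le1$ w.o.p.

For fixed $x$, $M(x)$ is the final value of a martingale with bounded increments, indexed by space-time points. Its predictable bracket is at most
\[
C\sum_{t<T_1}\sum_{x'}p_{T_1-1-t}(x'-x)^2\big(\one_{\{\eta_t(x')\ne\hat\eta_t(x')\}}+|\hat\varphi_t(x')|\big).
\]
The part with $\hat\varphi$ is $O(1)$, and the last $\tau_0+1$ times contribute $O(\sqrt{\tau_0})$. For earlier times, the remaining spatial sum is at most $C(T_1-t)^{-1/2}$. By \eqref{eq:disc}, its conditional expectation at lag $\tau_0$ is smaller by a factor $\tO(\tau_0^{-1/4})$. By Lemma~\ref{lem:avg}, the bracket is w.o.p.
\[
\tO\big(R\tau_0^{-1/4}+\tau_0^{1/2}\big)=\tO(R^{2/3}).
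\]
Freedman's inequality \cite{fr} states that a martingale with increments bounded by $C$ satisfies $\mathbb P(|M|>s,\langle M\rangle\le V)\le2\exp(-s^2/(2V+2Cs))$. We conclude that w.o.p.
\begin{equation}\label{eq:close}
h_{T_1}-\hat h_{T_1}=g_{T_1}-\Phi_{T_1}+\tO(R^{1/3}).
\end{equation}

\emph{Step 5: conclusion.} On $|y|\le4\ell r$ we have $g_{T_1}-\Phi_{T_1}=a$. Since $|a_1|\le C$, this interval contains the translate of $B_3$ centred at $-x_*+\lfloor\tau/2\rfloor$. There is no tilt after time $T_1$. We apply Lemma~\ref{lem:tv} at that time, with $H$ of order $R^{1/3}$ up to logarithms; note that $\eps r\le R^{1/3}$ and $H\le r^{1/2}$. It gives
\[
\cR W(\eta_0)-\Xi(\varphi)\lesssim R^{1/3}(r^{-1/2}\vee\eps^{1/2})\le L^{1/3}r^{-1/6}\vee N^{-0.02}\le L^{-10}.
\]
With \eqref{eq:taylor}, this proves i).

For ii), repeat Steps 3 and 4 with $\varphi=0$ and with $T$ in place of $T_1$. Then $h_T-\hat h_T=g_T+\tO(R^{1/3})$, and by \eqref{eq:heat}, w.o.p.
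\[
u_r(\eta_T(\cdot-x_*))=u_r(\hat\eta_T(\cdot-x_*))+z+\tO(r^{-1/2}R^{1/3}).
\]
The result follows with $m_i=\E_\flat[u_r(\hat\eta_T(\cdot-x_*))^i]$.
\end{proof}

\subsection{Renormalisation Step}
Let $r_k=L^{100+k}$, for the boundedly many $k\ge0$ with $r_k\le S'$. Let $\cR^{(k)}$ be the composition of the operators $\cR$ from scale $r_0$ to scale $r_k$. Put $e_\theta(n)=(e^{\theta(n-\rho)}-1)/\theta$, with $e_0(n)=n-\rho$, and
\[
f^0=\cP_{r_0^2}1,\qquad f^1=r_0^{1/2}\,\cP_{r_0^2}e_\theta,\qquad f^2=u_{r_0}^2 .
\]
These are $r_0$-observables. By \eqref{eq:duhamel} and Lemma~\ref{lem:apriori}, $f^i=(u_{r_0})^i+\tO(L^{-5})$.

\begin{lemma}\label{lem:rg}
Let $d\in\{1,2\}$. For every $r_0$-observable $W\lesssim1$ there are coefficients $\alpha_i(W)\lesssim1$, linear in $W$ and continuous in $\theta$, such that for all $k$,
\[
\cR^{(k)}\Big(W-\sum_{i=0}^d\alpha_i(W)f^i\Big)\lesssim L^{-k(d+1)/2}.
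\]
\end{lemma}

\begin{proof}
We first construct $f^0_k,\dots,f^d_k$ in the span of $f^0,\dots,f^d$ such that
\begin{equation}\label{eq:basis}
\cR^{(k)}f^i_k=(u_{r_k})^i+\tO(L^{-5}),\qquad\cR^{(j)}f^i_k\lesssim L^{d(k-j)/2}\quad(j\le k).
\end{equation}
Start with $f^i_0=f^i$. Apply Proposition~\ref{prop:step} ii) to the main term in \eqref{eq:basis}, and item i), truncated at degree $d$, to the error. With $z=L^{-1/2}u_{r_{k+1}}$ this gives
\[
\cR^{(k+1)}f^i_k=\sum_{j=0}^dA_{ij}z^j+\tO(L^{-5-(d+1)/2}).
\]
Up to $\tO(L^{-5})$, the matrix $A$ is triangular with unit diagonal and entries $\tO(1)$. So its inverse has entries $\tO(1)$, and
\[
g^i_k:=\sum_j(A^{-1})_{ij}f^j_k\qquad\text{satisfies}\qquad\cR^{(k+1)}g^i_k=z^i+\tO(L^{-5-(d+1)/2}).
\]
Then $f^i_{k+1}:=L^{i/2}g^i_k$ satisfies \eqref{eq:basis}.

Next we construct $W_k$ with $\cR^{(j)}W_k\lesssim L^{-j(d+1)/2}$ for $j\le k$. Set $W_0=W$ and
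\[
W_{k+1}=W_k-\sum_{i=0}^dc_i(\cR^{(k)}W_k)\,g^i_k .
\]
The coefficients are $\tO(L^{-k(d+1)/2})$. The bound for $j=k+1$ follows from Proposition~\ref{prop:step} i). For $j\le k$, \eqref{eq:basis} gives
\[
\cR^{(j)}(W_{k+1}-W_k)\lesssim L^{-k(d+1)/2+d(k-j)/2}\le L^{-j(d+1)/2}.
\]
The coordinates of $g^i_k$ with respect to $f^0,\dots,f^d$ are $\tO(L^{dk/2})$, so those of $W_{k+1}-W_k$ are $\tO(1)$. The last $W_k$ has the required form. As the number of steps is bounded, the losses remain powers of $\log N$. Every step is linear in $W$ and continuous in $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bg}}
We first close the induction. Take $\theta=0$, $d=1$ and $W=\cP_{r_0^2}F_N$ in Lemma~\ref{lem:rg}, and define a new $\tilde F$ by $a_0=\alpha_0(W)$ and $a_1=r_0^{1/2}\alpha_1(W)$. From regular data, its expectation at time $r_k^2$ is $\tO(r_0/r_k)$. By the Markov property and Lemma~\ref{lem:apriori} ii), the same bound holds at all later times up to $S'^2$. For $t\le r_0^2$ we use $\tilde F\lesssim r_0^{1/2}$. Altogether the expectation is $\tO(r_0^{3/2}(1+t)^{-1/2})$. With Lemma~\ref{lem:apriori} ii), this proves $\mathsf H(S')$.

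For the rest of the paper we take $S=N^{0.67}$, so that $S'=R_*$, and keep the corresponding $v$, $c_*$ and $\cP_t$. Theorem~\ref{thm:bg} is the case $\theta=0$ of the next result.

\begin{proposition}\label{prop:bg}
Let $W$ depend on finitely many sites. Then $\bar W\in C^2(0,2K)$. There are coefficients $b_i(W)$, linear in $W$ and continuous in $\theta$, such that on regular configurations
\begin{equation}\label{eq:bg}
|\cP_t(W-b_0-b_1e_\theta-b_2Q)|\le\Lambda(1+t)^{-3/4},\qquad t\le R_*^2.
\end{equation}
Uniformly in $\rho$ and $\theta$, $b_i(W)-\bar W^{(i)}(\rho)/i!\to0$.
\end{proposition}

\begin{proof}
Let $r_0\le r\le N^{1/20}$ and $|\lambda|\le r^{-1/2}$. Let $\eta^\lambda$ be distributed as $\nu_{\rho+\lambda}$ on $[-\ell r,\ell r]$ and flat elsewhere. By \eqref{eq:subgauss} it is regular w.o.p. The value of $W$ at time $r^2$ involves $O(r^4)$ jumps, so replacing $q^N$ by $q$ and removing the weight costs $O(\eps r^4)$. By Lemma~\ref{lem:basic} ii) and stationarity,
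\begin{equation}\label{eq:ident}
\E[\cP_{r^2}W(\eta^\lambda)]=\bar W(\rho+\lambda)+O(N^{-1/4}\|W\|_\infty).
\end{equation}
In particular, for $W=1$, $e_\theta$ and $Q$ the left-hand side equals $1$, $\lambda$ and $\lambda^2$, up to $O(N^{-1/4})$.

Write $\alpha(W)=\alpha_2(\cP_{r_0^2}W)$ for the last coefficient in Lemma~\ref{lem:rg} with $d=2$. We show that $\alpha(Q)$ is not too small. Take $r=r_k$, with $k$ the largest index such that $r_k\le N^{1/20}$, and put $\phi(\lambda)=\E[\cR^{(k)}f^2(\eta^\lambda)]$. By the lemma with $d=1$, $\phi$ is within $\tO(L^{-k})$ of an affine function. By the lemma with $d=2$, $\lambda^2-\alpha(Q)\phi(\lambda)$ is within $\tO(L^{-3k/2})$ of an affine function. Taking the second difference with step $r_k^{-1/2}$, we get
\[
r_0^{-1}L^{-k}\lesssim|\alpha(Q)|L^{-k}+L^{-3k/2}.
\]
Since $L^{k/2}\ge r_0^2$, it follows that $1/|\alpha(Q)|\lesssim r_0$.

Set $b_2=\alpha(W)/\alpha(Q)$. Then $W-b_2Q\lesssim r_0$, and its coefficient of $f^2$ vanishes. Lemma~\ref{lem:rg} gives $b_0,b_1\lesssim r_0^{3/2}$ such that, for every $k$,
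\[
\cP_{r_k^2}(W-b_0-b_1e_\theta-b_2Q)\lesssim r_0^{5/2}r_k^{-3/2}.
\]
The other times are treated as above, which gives \eqref{eq:bg} with $\tO(r_0^3)$ in place of $\Lambda$.

Finally take $r=\lfloor N^{1/20}\rfloor$ and $\delta=r^{-1/2}$. By \eqref{eq:bg} and \eqref{eq:ident},
\[
\sup_{|\lambda|\le\delta}\big|\bar W(\rho+\lambda)-b_0-b_1\lambda-b_2\lambda^2\big|\le C\Lambda\delta^3\le\delta^{5/2}.
\]
The function $\bar W$ does not depend on $N$, and this holds for all large $N$ and all $\rho\in J\cap N^{-1}\Z$. Thus, locally uniformly, $\bar W$ is within $C\delta^{5/2}$ of a quadratic polynomial on every interval of small length $\delta$. The coefficients of order $i$ of two such polynomials, on nested intervals of comparable length, differ by $O(\delta^{5/2-i})$. Summing over dyadic lengths, as in Campanato's criterion, shows that $\bar W$ is locally $C^{2,1/2}$ and that $b_i=\bar W^{(i)}(\rho)/i!+O(\delta^{5/2-i})$.
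\end{proof}

\section{Fluctuations of the Height Function}
We now prove Theorem~\ref{thm:kpz}. In microscopic formulas we write $\rho$ for $\rho_N$. We take $C_0=4\sup_J|\bar F''|+1$. Expressions with $\theta$ in the denominator are defined by continuity at $\theta=0$.

\subsection{The Microscopic Cole-Hopf Transformation}
Define $V_\theta(n)$ by
\[
\sum_kq^N_n(k)\,e^{\theta(k-\rho/2)}=1+\tfrac12\theta e_\theta(n)+\theta\eps V_\theta(n).
\]
The left-hand side and the first two terms on the right are, respectively,
\[
1+\tfrac\theta2(n-\rho)+\theta\eps F_N(n)+\tfrac{\theta^2}2\big(\tfrac14(n-\rho)^2+\Gamma(n)\big)
\quad\text{and}\quad
1+\tfrac\theta2(n-\rho)+\tfrac{\theta^2}4(n-\rho)^2,
\]
up to $O(|\theta|\eps^2)$. Hence $V_\theta=F_N-\frac{\theta}{8\eps}Q+O(\eps)$. The functions of $n$ form a finite-dimensional space, so Proposition~\ref{prop:bg} gives, uniformly in $\theta$,
\[
b_2(V_\theta)=\tfrac12\bar F''(\rho)-\frac\theta{8\eps}+o(1).
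\]
The left-hand side is continuous in $\theta$. We fix $\theta=\eps(\vartheta+o(1))$ for which it is exactly zero. With $b_i=b_i(V_\theta)$, put
\[
V=V_\theta-b_0-b_1e_\theta,\qquad\gamma=1+\theta\eps b_0,\qquad v_N=\frac{\frac12+\eps b_1}\gamma,\qquad c_N=\frac\rho2+\frac{\log\gamma}\theta .
\]
These constants have the stated expansions, and $|\cP_tV|\le\Lambda(1+t)^{-3/4}$ for $t\le R_*^2$.

Let $Z_t=e^{\theta\mathsf h_t}$ and $Y_t=(Z_t-1)/\theta$. From here on $p_t$ has parameter $v_N$. Since $Z_te_\theta(\eta_t)=\nabla Y_t$, we have the exact equation
\begin{equation}\label{eq:Y}
Y_{t+1}=p_1\star Y_t+\mu_t+\eps\gamma^{-1}Z_tV(\eta_t).
\end{equation}
Given $\cF_t$, the variables $\mu_t(x)=Z_t(x)(\xi_t(x)+O(\eps))$ are centred and independent.

The weight in $\cP_t$ was centred with $c_*$, and $Z$ is centred with $c_N$. The difference is harmless:
\begin{equation}\label{eq:centre}
\theta(c_N-c_*)R_*^2\to0 .
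\end{equation}
To see this, start from the flat configuration and let $z_t=N^{-1}\sum_x\E[2\wedge e^{\theta\zeta_t(x)}]$. By Lemma~\ref{lem:apriori} ii), $z_t=1+o(1)$ uniformly in $t\le R_*^2$. Summing \eqref{eq:Y} over $x$ gives
\[
z_{t+1}=e^{\theta(c_N-c_*)}\big(z_t+O(\eps^2\Lambda(1+t)^{-3/4})\big).
\]
The errors add up to $o(1)$. Taking logarithms and summing over $t$ proves \eqref{eq:centre}.

\subsection{Restriction to Regular Configurations}
Assume for now that $\mathscr H_0$ is smooth and deterministic, and that
\begin{equation}\label{eq:smooth}
h_0(x)=\lfloor\rho x+\sqrt N\mathscr H_0(x/N)\rfloor .
\end{equation}
Fix $M>\|\mathscr H_0\|_\infty$. Let $\sigma$ be the first time at which $\max_x|\mathsf h_t(x)|>M\sqrt N$ or $\eta_t$ is not $\ell$-regular. Up to time $\sigma$, $Z$ and $1/Z$ are bounded by a constant $C_M$. Define
\[
\mathcal M_T=\sum_{t<T\wedge\sigma}p_{T-1-t}\star\mu_t,\qquad
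\mathcal E_T=\frac\eps\gamma\sum_{t<T}p_{T-1-t}\star\big(Z_tV(\eta_t)\big),
\]
so that $Y_T=p_T\star Y_0+\mathcal M_T+\mathcal E_T$ for $T\le\sigma$.

\begin{lemma}\label{lem:error}
W.o.p., for all $T\le\sigma\wedge T_0N^2$, we have $\max_x|\mathcal E_T(x)|\le N^{0.49}$, and $\eta_T$ is $\ell$-regular.
\end{lemma}

\begin{proof}
Let $\tau=\lfloor R_*^2\rfloor$ and $G_t(x)=(Z_t(x)\wedge 2C_M)V(\eta_t(x))\one_{\{\sigma>t-\tau\}}$. Consider the event $\{\sigma>t-\tau\}$. By Lemma~\ref{lem:apriori} ii) and \eqref{eq:centre}, w.o.p.\ the configuration stays regular and $Z$ stays below $2C_M$ up to time $t$. The bound on $\cP_sV$ then shows that Lemma~\ref{lem:avg} applies with $\beta(s)=C_M'\Lambda(1+s)^{-3/4}$. Its second form gives
\[
\eps\sum_{t,x}\chi_t(x)G_t(x)\lesssim\eps\Lambda\Big(R_*^{1/2}\max_t\|\chi_t\|_1+R_*^{-3/2}\sum_t\|\chi_t\|_1+R_*^{1/2}\|\chi\|_2\Big).
\]
For $\mathcal E_T(x)$, the three norms of $\chi$ are $O(1)$, $O(N^2)$ and $O(N^{1/2})$ by \eqref{eq:heat}. Hence $\mathcal E_T(x)\lesssim\Lambda N^{0.48}$.

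For $\mathcal E_T(x)-\mathcal E_T(x+d)$ with $1\le d\le R_*$, they are $O(1)$, $O(dN)$ and $O(d^{1/2})$. This increment is therefore $\tO(\Lambda N^{-0.16}d^{1/2})$. By Azuma's inequality, the increment of $\mathcal M_T$ is at most $d^{1/2}\log N$ w.o.p., and that of $p_T\star Y_0$ is $O(d^{1/2})$. As $1/Z\le C_M$, the configuration $\eta_T$ is $O(\log N)$-regular, and in particular $\ell$-regular.
\end{proof}

Consequently, if $\sigma\le T_0N^2$, then w.o.p.\ it is the bound on the height that fails at time $\sigma$.

\subsection{Characterisation of the Limit Point}
\begin{proof}[Proof of Theorem \ref{thm:kpz}]
We begin with the initial data \eqref{eq:smooth}. Let
\[
\mathscr Y^N_t(u)=N^{-1/2}\big(p_{tN^2}\star Y_0+\mathcal M_{tN^2}\big)(Nu-v_NtN^2),
\]
with the same interpolation as for $\mathscr H^N$. The first term converges uniformly. The variables $\mu_t\one_{\{t<\sigma\}}$ are bounded, so by Burkholder's inequality and the heat kernel estimates, the increments of the second term have $L^p$ norm at most $C_{p,M}(|t-t'|^{1/4}+|u-u'|^{1/2})$. Thus $\mathscr Y^N$ is tight in $C([0,T_0]\times\T)$, with bounded moments.

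For smooth $\phi$, summation by parts shows that
\[
\langle\mathscr Y^N_t,\phi\rangle-\langle\mathscr Y^N_0,\phi\rangle-\frac18\int_0^t\langle\mathscr Y^N_s,\Delta\phi\rangle\,ds
\]
is a martingale up to a vanishing error, since $\frac12v_N(1-v_N)\to\frac18$. Its jumps tend to zero, and its predictable bracket is
\begin{equation}\label{eq:bracket}
\frac1{N^3}\sum_{s<tN^2\wedge\sigma}\ \sum_x\phi\Big(\frac{x+v_Ns}N\Big)^2Z_s(x)^2\,\Gamma(\eta_s(x))+o(1).
\end{equation}

We may replace $\Gamma(\eta_s(x))$ by $\bar\Gamma(\rho)$ in \eqref{eq:bracket}. Indeed, by Proposition~\ref{prop:step} i), $\cP_{r_1^2}\Gamma$ is within $\tO(L^{-1/2})$ of a constant. By \eqref{eq:ident} with $\lambda=0$, the constant can be taken to be $\bar\Gamma(\rho)$. During a time $\tau=r_1^2$, $Z$ changes by a factor $1+O(\eps\tau)$. So Lemma~\ref{lem:avg} applies to $Z_s^2(\Gamma(\eta_s)-\bar\Gamma(\rho))\one_{\{\sigma>s-\tau\}}$ with $\beta$ bounded and $\beta(\tau)\lesssim L^{-1/2}$. After a union bound over the upper limit of summation, it bounds the cost of the replacement by $\tO(L^{-1/2})$.

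Let $(\mathscr Y,\sigma_\infty)$ be a limit point of $(\mathscr Y^N,T_0\wedge\sigma/N^2)$. By Lemma~\ref{lem:error}, the rescaled $Z$ equals $1+\vartheta\mathscr Y^N+o(1)$ up to time $\sigma$. In the filtration generated by $\mathscr Y$ and $t\wedge\sigma_\infty$, the process $\mathscr Y$ therefore solves the martingale problem with drift $\frac18\Delta$ and bracket
\[
\bar\Gamma(\rho)\int_0^{t\wedge\sigma_\infty}\big\langle(1+\vartheta\mathscr Y_s)^2,\phi^2\big\rangle\,ds .
\]
Such a martingale is a stochastic integral against a white noise on an extension of the probability space; see \cite{ks,bg}. By pathwise uniqueness, $\mathscr Y$ agrees with the solution of \eqref{eq:she} up to time $\sigma_\infty$.

Let $\mathscr H$ be the corresponding Cole-Hopf solution. By Lemma~\ref{lem:error}, on $\{\sigma_\infty<T_0\}$ the supremum of $|\mathscr H|$ over $[0,T_0]\times\T$ is at least $M$. The probability of this tends to zero as $M\to\infty$, because $\mathscr H$ is continuous. Since $T_0$ is arbitrary, $\mathscr H^N$ converges to $\mathscr H$.

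Now let the initial data be deterministic and converge uniformly to a continuous $\mathscr H_0$. For every $\delta>0$ and large $N$, they lie within $\delta\sqrt N$ of data of the form \eqref{eq:smooth}. By Lemma~\ref{lem:basic} i), the two rescaled heights stay within $\delta$ at all times, and the same is true of the Cole-Hopf solutions. We conclude by letting $\delta\to0$. Random initial data are reduced to this case by Skorohod's representation theorem and conditioning.
\end{proof}

\appendix
\section{On the Stationary Measures of the Unperturbed Model}\label{app}
\begin{proof}[Proof of Proposition \ref{prop:nu}]
For the kernel $q$, formula \eqref{eq:duhamel} holds on $\Z$ with $v=\frac12$, $c_*=\frac\rho2$ and $D=0$.

\emph{Existence.} Start from $h_0(x)=\lfloor\rho x+U\rfloor$, with $U$ uniform on $[0,1]$. The law of $\eta_t$ is translation invariant. By \eqref{eq:heat} and Azuma's inequality, it satisfies \eqref{eq:subgauss} for every $t$. The chain is Feller, so a limit point of the Ces\`aro averages is stationary. It satisfies \eqref{eq:subgauss}, and hence has density $\rho$ almost surely.

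\emph{Uniqueness.} Let $\eta,\eta'$ be independent samples of two measures with the stated properties. Divide $\Z$ into blocks of length $m$, with a uniformly chosen offset. In each block, add particles to $\eta'$ or remove particles from it, by a fixed rule, to obtain a configuration $\eta''$ with the same block sums as $\eta$. Both densities are $\rho$, so
\[
\omega_m:=\E|\eta'(0)-\eta''(0)|\to0\qquad\text{as }m\to\infty .
\]
The basic coupling creates no discrepancies. By translation invariance, $\E|\eta'_t(0)-\eta''_t(0)|\le\omega_m$ for all $t$.

The heights of $\eta$ and $\eta''$ can be chosen to agree at the ends of all blocks, and then differ by at most $2Km$. Apply Lemma~\ref{lem:basic} iii) to this difference restricted to a long union of blocks. Finite speed of propagation and translation invariance give $\mathbb P(\eta_t(0)\ne\eta''_t(0))\le Cm(1+t)^{-1/2}$. Letting $t\to\infty$ and then $m\to\infty$ shows that the two measures coincide.

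\emph{Variance.} In the stationary process,
\[
\E[(\eta_T(0)-\rho)^2]=\E\big[(p_T\star(\eta_0-\rho)(0))^2\big]+\bar\Gamma(\rho)\sum_{t<T}\|\nabla p_t\|_2^2 .
\]
The first term tends to zero, by summation by parts and \eqref{eq:subgauss}. Since $\|p_t\|_2^2-\|p_{t+1}\|_2^2=\frac14\|\nabla p_t\|_2^2$, the last sum tends to $4$.
\end{proof}

\end{document}
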